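\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\fr}{\mathfrak}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\DInd}{DInd}
\DeclareMathOperator{\tr}{tr}

\title{The Balian--Low theorem for connected unimodular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a square-integrable irreducible projective representation of a connected, noncompact, unimodular locally compact group. We prove that the orbit of a smooth or $L^1$-localized vector contains no Riesz basis. Consequently, a relatively dense set can be removed from every localized coherent frame, and for amenable groups the necessary density conditions for frames and Riesz sequences are strict. Theorems of this kind were known for nilpotent groups. Neither connectedness nor unimodularity can be omitted. We also show that localized coherent frames over noncompact unimodular amenable groups have subframes of density arbitrarily close to the critical one. Finally, we rule out well-localized Riesz bases of shearlets for $L^2(\R^2)$, and of wavelets for the Hardy space, with arbitrary index sets.
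\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable unimodular locally compact group with Haar measure $\mu$. Let $(\pi,\HH)$ be a \emph{discrete series}, that is, an irreducible square-integrable projective unitary representation. We call $\pi$ \emph{ordinary} if its cocycle is trivial. With $V_gf(x)=\langle f,\pi(x)g\rangle$, the formal degree $d_\pi$ is defined by $\|V_gf\|_2^2=d_\pi^{-1}\|f\|^2\|g\|^2$.

Fix an open, symmetric, relatively compact unit neighbourhood $Q$ and put $MF(x)=\sup_{z\in Q}|F(xz)|$. As in \cite{CV}, let $\mathcal B^p_\pi=\{g:MV_gg\in L^p(G)\}$. If $G$ is amenable, fix a strong F\o lner sequence $(E_n)$. Thus $\mu(E_nC\cap E_n^cC)=o(\mu(E_n))$ for every compact $C$. The Beurling densities of $\Lambda\subset G$ are
\[
D^-(\Lambda)=\liminf_n\inf_{x\in G}\frac{\#(\Lambda\cap xE_n)}{\mu(E_n)},\qquad
D^+(\Lambda)=\limsup_n\sup_{x\in G}\frac{\#(\Lambda\cap xE_n)}{\mu(E_n)}.
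\]
A set is \emph{relatively dense} if it meets every left translate of some compact set.

\subsection*{Known results}
Suppose $G$ is amenable. Caspers and van Velthoven \cite{CV} showed that a frame $\pi(\Lambda)g$ with $g\in\mathcal B^2_\pi$ has $D^-(\Lambda)\ge d_\pi$. Their main theorem says that if $g\in\mathcal B^1_\pi$ \emph{and the inequality is strict}, then a set of positive density can be removed from the frame. This leaves two questions. Is strictness automatic, so that every localized frame is overcomplete? And can one remove enough to approach the density $d_\pi$?

A positive answer to the first question is called a Balian--Low theorem. For Gabor systems with arbitrary index sets it was proved in \cite{AFK,GOR}; see also \cite{LMZ}. Gr\"ochenig, Romero, Rottensteiner and van Velthoven \cite{GRRV} proved it for homogeneous groups. The best general result is that of Enstad and van Velthoven \cite{EV}, for smooth vectors and simply connected nilpotent Lie groups. The proofs in \cite{AFK,GOR,GRRV,EV} deform either the index set or the representation. For other connected groups we know only of results for special vectors or index sets, such as Seip's theorem on Bergman kernels \cite{Se}.

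The second question was posed in \cite{CV}. Bownik and van Velthoven \cite{BV} answered it under a doubling condition, which covers nilpotent groups but excludes exponential growth.

\subsection*{New results}
Let $\mathcal D_\pi$ be the span of the vectors $\pi(F)v=\int F(x)\pi(x)v\,dx$, where $v\in\HH$ and $F\in L^2(G)$ has compact support. We call $g$ \emph{localized} if it is a limit of elements of $\mathcal D_\pi$ in the norm
\[
\|g\|_*=\sup_{\|f\|=1}\|MV_gf\|_2 .
\]
All vectors in $\mathcal B^1_\pi$ are localized. So are all smooth vectors if $G$ is a Lie group, even when $\pi$ is not integrable (Lemma \ref{lem:loc}).

\begin{main}\label{A}
Let $G$ be connected, noncompact and unimodular, and let $\pi$ be a discrete series. If $g_1,\dots,g_m$ are localized and $\Lambda_1,\dots,\Lambda_m\subset G$, then $(\pi(\lambda)g_i)_{i\le m,\,\lambda\in\Lambda_i}$ is not a Riesz basis for $\HH$.
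\end{main}

\begin{main}\label{B}
Let $G$ and $\pi$ be as in Theorem \ref{A}, and let $g\ne0$ be localized.
\begin{enumerate}
\item If $\pi(\Lambda)g$ is a frame, then so is $\pi(\Lambda\setminus\Gamma)g$ for some relatively dense $\Gamma\subset\Lambda$.
\item Let $G$ be amenable. For $0<c_1\le c_2$ there is $\delta>0$ with the following properties. If $\pi(\Lambda)g$ is a frame with bounds $c_1,c_2$, then $D^-(\Lambda)\ge d_\pi+\delta$. If it is a Riesz sequence with these bounds, then $D^+(\Lambda)\le d_\pi-\delta$.
\item Let $\Lambda$ be a lattice, with $G$ not necessarily amenable. Then $d_\pi\operatorname{covol}(\Lambda)<1$ if $\pi(\Lambda)g$ is a frame, and $d_\pi\operatorname{covol}(\Lambda)>1$ if it is a Riesz sequence.
\end{enumerate}
\end{main}

These theorems cover unimodular solvable groups of exponential growth, semisimple groups, and mixed groups such as the Jacobi group. Representations that are square-integrable modulo the centre are covered as projective representations of the quotient. In particular, Theorem \ref{B}(2) contains the main theorem of \cite{EV}. For connected groups, Theorem \ref{B}(1) removes both the density hypothesis and amenability from the main theorem of \cite{CV}.

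None of the hypotheses on $G$ in Theorem \ref{A} can be omitted.
\begin{itemize}
\item For compact $G$, every nonzero orbit contains a basis.
\item The disconnected group $\Z\times\mathbb T$ acts on $\ell^2(\Z)$ by translations and modulations. The smooth vector $\delta_0$ generates an orthonormal basis.
\item The connected nonunimodular group $\C\rtimes\C^\times$ has a square-integrable irreducible representation on $L^2(\C)$. The three tensor Meyer wavelets, whose Fourier transforms lie in $C_c^\infty(\C\setminus\{0\})$, generate an orthonormal basis.
\end{itemize}

The next theorem answers the second question in the generality in which it was asked. Its proof adapts the method of \cite{BV}.

\begin{main}\label{Cthm}
Let $G$ be noncompact, unimodular and amenable, and let $\pi(\Lambda)g$ be a frame with $g\in\mathcal B_\pi^2$. For every $\varepsilon>0$ there is $\Lambda'\subset\Lambda$ such that $\pi(\Lambda')g$ is a frame and $D^+(\Lambda')\le d_\pi+\varepsilon$.
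\end{main}

So, if $G$ is also connected and $g$ is localized, the infimum of the densities of subframes is exactly $d_\pi$, and it is never attained.

Our method also applies to some important nonunimodular groups. For $d\ge1$ let
\begin{equation}\label{eq:shear}
H=\left\{h=\begin{pmatrix}a&\sqrt a\,s\\0&\sqrt a\,I_{d-1}\end{pmatrix}:a>0,\ s\in\R^{d-1}\right\},\qquad
\pi(b,h)\psi=\frac{\psi(h^{-1}(\cdot-b))}{|\det h|^{1/2}}.
\end{equation}
This representation of $\R^d\rtimes H$ gives wavelets for $d=1$ and shearlets for $d\ge2$. Let $\HH_\pm\subset L^2(\R^d)$ consist of the functions whose Fourier transforms vanish outside $O_\pm=\{\pm\xi_1>0\}$.

\begin{main}\label{D}
There is $N=N(d)$ with the following property. Let $\HH=\HH_+$, or let $d$ be even and $\HH=L^2(\R^d)$. Suppose $\psi_1,\dots,\psi_m\in\HH$ satisfy $\widehat\psi_i\in C^N$ and
\begin{equation}\label{eq:decay}
|\partial^\beta\widehat\psi_i(\xi)|\le c\,(1+|\xi|+|\xi_1|^{-1})^{-N}\qquad(|\beta|\le N).
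\end{equation}
Then $(\pi(\lambda)\psi_i)_{i\le m,\,\lambda\in\Lambda_i}$ is not a Riesz basis for $\HH$, for any sets $\Lambda_i\subset\R^d\rtimes H$.
\end{main}

Condition \eqref{eq:decay} holds for the classical band-limited shearlets, and for compactly supported ones with enough smoothness and directional vanishing moments. For $d=1$, Theorem \ref{D} is an analogue for arbitrary index sets of Auscher's theorem on dyadic wavelets in the Hardy space \cite{Au}. For $d=2$, shearlet Riesz bases with poorly localized generators exist \cite{FM}, while well-localized orthonormal ones have been expected not to; see \cite{KL} and the partial results in \cite{Ho}. Theorem \ref{D} confirms this for systems generated by the shearlet group. It says nothing about cone-adapted systems.

\subsection*{Method}
A localized Riesz basis makes two projections in a crossed product equivalent. One comes from $\pi$ and the other from the index set. We attach an integer to each. The integer of the index set is zero, because the space of separated subsets of $G$ is connected and contains the empty set. The main work is to show that the integer of $\pi$ is never zero.

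The principle that an index obstructs localized bases is familiar from the theory of Wannier functions; see Ludewig and Thiang \cite{LT}. Spaces of point sets and their operator algebras were used for density questions in \cite{ER,LMZ}. The use of $K$-theory to constrain discrete series goes back to Rosenberg \cite{Ro}, and Section \ref{sec:nonzero} adapts an argument of Lafforgue \cite{La}. The deep results that we quote are stated in Section \ref{sec:tools}.

\section{Localized vectors}

For a family $\Lambda$ in $G$ let $\Rel(\Lambda)=\sup_x\#(\Lambda\cap xQ)$. Suppose $g\neq0$ and $\pi(\Lambda)g$ has Bessel bound $c_2$. Testing on $f=\pi(x)g$ and using the continuity of $|V_gg|$ bounds $\Rel(\Lambda)$ in terms of $g$ and $c_2$.

Since $|F(\lambda)|\le MF(x)$ for $x\in\lambda Q$, we have for $E\subset G$
\begin{equation}\label{eq:samp}
\sum_{\lambda\in\Lambda\cap E}|V_gf(\lambda)|^2\le\frac{\Rel(\Lambda)}{\mu(Q)}\int_{EQ}(MV_gf)^2\,d\mu,
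\qquad
\#(\Lambda\cap E)\le\frac{\Rel(\Lambda)}{\mu(Q)}\,\mu(EQ).
\end{equation}
If $F$ is supported in a compact set $C$, then $MV_{\pi(F)v}f(x)^2\le\|F\|_2^2\int_{QC}|V_vf(xy)|^2dy$. Hence
\begin{equation}\label{eq:gard}
\|\pi(F)v\|_*\le d_\pi^{-1/2}\mu(QC)^{1/2}\|F\|_2\|v\|.
\end{equation}
In particular, localized vectors have finite norm $\|\cdot\|_*$ and lie in $\mathcal B^2_\pi$. We write $F^\sharp(y)=\sup_{z\in Q}|F(zy)|$.

Recall that $\pi$ lifts to an ordinary representation of a central extension of $G$ by $\mathbb T$ \cite{Ma}. Smooth vectors are those of the lift.

\begin{lemma}\label{lem:loc}
Vectors in $\mathcal B^1_\pi$ are localized. If $G$ is a Lie group, smooth vectors are localized.
\end{lemma}
\begin{proof}
Smooth vectors lie in $\mathcal D_\pi$ by the Dixmier--Malliavin theorem \cite{DM}.

Let $g\in\mathcal B_\pi^1$ be a unit vector. Then $g=\pi(F)g$ with $F=d_\pi V_gg$, and $F^\sharp(y)=MF(y^{-1})$ is integrable. For compact $C$, the vector $g'=g-\pi(1_CF)g$ satisfies
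\[
MV_{g'}f(x)\le\int_{QC^c}F^\sharp(y)\,|V_gf(xy)|\,dy .
\]
By Minkowski's inequality, $\|g'\|_*\le d_\pi^{-1/2}\int_{QC^c}F^\sharp$. This tends to $0$ as $C$ exhausts $G$.
\end{proof}

Suppose $G$ is connected. The kernel of the lift of $\pi$ is compact, by square-integrability. Let $G'$ be the quotient of the central extension by this kernel. We call $(G',\pi)$ the \emph{normal form} of $(G,\pi)$. The group $G'$ is connected and unimodular, and $\pi$ is a faithful ordinary discrete series of it. Its centre is the circle $Z$ of scalars, and $G'/Z$ is the quotient of $G$ by a compact normal subgroup.

Moreover, $G'$ is a Lie group. Indeed, by the Gleason--Yamabe theorem it has a compact normal subgroup $C$ with Lie quotient. Being connected, $G'$ acts trivially on the discrete dual of $C$, so $\pi|_C$ is isotypic. Hence $C$ has a faithful finite-dimensional representation. Thus $C$, and therefore $G'$, is a Lie group.

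Passing to the normal form, or to a finite cover, does not change $\mathcal D_\pi$. One pulls $F$ back or integrates it over the compact fibres, adjusting by the scalar phases.

\section{A topological obstruction}\label{sec:obs}

In this section $G$ is a connected Lie group, not necessarily unimodular. It has left Haar measure $\mu$, modular function $\Delta$ and left regular representation $L$.

For a compact metrizable $G$-space $Y$, let $\mathcal A(Y)=C(Y)\rtimes_rG$. We use the following model. Consider continuous kernels $k_\omega(x,y)$ on $Y\times G\times G$ which satisfy $k_{s\omega}(sx,sy)=k_\omega(x,y)$ and vanish when $x^{-1}y$ is outside some compact set. Each $k_\omega$ is an integral operator on $L^2(G)$, and $\mathcal A(Y)$ is the completion in the norm $\sup_\omega\|k_\omega\|$. The usual element $a\in C_c(G\times Y)$ corresponds to $k_\omega(x,y)=\Delta(x^{-1}y)^{1/2}a(x^{-1}y,x^{-1}\omega)$.

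An element of $\mathcal A(Y)$ is thus a strongly continuous family $(a_\omega)$ with $a_{s\omega}=L_sa_\omega L_s^*$. So evaluation at a point with dense orbit is faithful. The algebra $\mathcal A(\pt)$ is $C_r^*(G)$ in the right regular representation. It sits in each $\mathcal A(Y)$ as constant families.

\begin{definition}
An \emph{index map} for $G$ is a family of homomorphisms $\Phi_Y:K_0(\mathcal A(Y))\to K^0(Y)$ which is natural for continuous equivariant maps of compact metrizable $G$-spaces. A projection $p\in C_r^*(G)$ is \emph{charged} if $\Phi_{\pt}[p]\ne0$ for some index map.
\end{definition}

Put $\|F\|_\sharp=\int F^\sharp\Delta^{-1/2}d\mu$ for continuous $F$. If $x\in\lambda Q$, then
\[
\int|\zeta|\,|L_\lambda F|\,d\mu\le\int F^\sharp(y)|\zeta(xy)|\,dy .
\]
Squaring, averaging over $x\in\lambda Q$ and using Minkowski's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{\lambda\in\Lambda}|\langle\zeta,L_\lambda F\rangle|^2\le\frac{\Rel(\Lambda)}{\mu(Q)}\|F\|_\sharp^2\,\|\zeta\|_2^2\qquad(\zeta\in L^2(G)).
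\end{equation}
In particular $\|F\|_\sharp<\infty$ implies $F\in L^2(G)$. By dominated convergence, such an $F$ is a $\|\cdot\|_\sharp$-limit of functions in $C_c(G)$.

\begin{proposition}\label{prop:obs}
Let $G$ be noncompact and let $(\pi,\HH)$ be an ordinary unitary representation. Let $e\in\HH$ be such that $V_e:\HH\to L^2(G)$ is an isometry and $p=V_eV_e^*$ is a charged projection in $C_r^*(G)$. Suppose each of $g_1,\dots,g_m$ is a finite sum of vectors $\pi(F)v=V_v^*F$, where
\[
F\text{ is continuous},\quad\|F\|_\sharp<\infty,\quad V_v:\HH\to L^2(G)\text{ is bounded},\quad V_vV_e^*\in C_r^*(G).
\]
Then no family $(\pi(\lambda)g_i)_{i\le m,\,\lambda\in\Lambda_i}$ is a Riesz basis for $\HH$.
\end{proposition}

\begin{proof}
Suppose there is such a Riesz basis. Fix a left-invariant Riemannian metric. By the lower Riesz bound and strong continuity, there is $r>0$ such that distinct points of each $\Lambda_i$ are at distance at least $2r$.

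\emph{The space.} Let $\Omega_1$ be the space of all subsets of $G$ with this separation property, including the empty set. In the vague topology of counting measures it is a compact metrizable $G$-space, on which $\Rel$ is bounded.

We claim that $\Omega_1$ is connected. The orbit closure of a finite set is connected because $G$ is connected. It contains $\emptyset$ because $G$ is noncompact. The union of these orbit closures is therefore connected, and it is dense. This proves the claim.

Put $\Omega=\Omega_1^m$, which is also connected. Let $Y\subset\Omega$ be the orbit closure of $\omega_0=(\Lambda_1,\dots,\Lambda_m)$.

\emph{The projections.} Choose $\varphi\in C_c(G)$ with $\|\varphi\|_2=1$, supported in the open ball of radius $r$ about the identity. For $\omega=(\Gamma_1,\dots,\Gamma_m)\in\Omega$ define
\[
(T_i^F)_\omega\zeta=\sum_{\gamma\in\Gamma_i}\langle\zeta,L_\gamma F\rangle L_\gamma\varphi .
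\]
If $F\in C_c(G)$, the kernel $\sum_\gamma\varphi(\gamma^{-1}x)\overline{F(\gamma^{-1}y)}$ shows that $T_i^F\in\mathcal A(\Omega)$. By \eqref{eq:bessel}, the same holds whenever $\|F\|_\sharp<\infty$. The functions $L_\gamma\varphi$, $\gamma\in\Gamma_i$, are orthonormal. So $q=\operatorname{diag}(T_1^\varphi,\dots,T_m^\varphi)$ is a projection in $M_m(\mathcal A(\Omega))$.

Write $g_i=\sum_j\pi(F_{ij})v_{ij}$. Let $t$ be the column with entries $t_i=\sum_jT_i^{F_{ij}}V_{v_{ij}}V_e^*\in\mathcal A(\Omega)$. Then
\[
(t_i)_\omega\zeta=\sum_{\gamma\in\Gamma_i}\langle V_e^*\zeta,\pi(\gamma)g_i\rangle L_\gamma\varphi .
\]
Hence $t=qtp$. The Riesz basis property says that $t_{\omega_0}$ maps the range of $p$ isomorphically onto the range of $q_{\omega_0}$.

Restrict to $Y$, where evaluation at $\omega_0$ is faithful. Then $t^*t$ is invertible in $p\mathcal A(Y)p$, and $u=t(t^*t)^{-1/2}$ satisfies $u^*u=p$ and $uu^*=q$. Thus
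\begin{equation}\label{eq:equiv}
[p]=[q]\quad\text{in }K_0(\mathcal A(Y)).
\end{equation}

\emph{The ranks.} Let $\Phi$ be an index map with $\nu=\Phi_\pt[p]\neq0$. Since $\Omega$ is connected, each class in $K^0(\Omega)$ has constant rank. Naturality for $\Omega\to\pt$ shows that $\Phi_\Omega[p]$ has rank $\nu$. The projection $q$ vanishes at the fixed point $(\emptyset,\dots,\emptyset)$. Naturality for the inclusion of that point shows that $\Phi_\Omega[q]$ has rank $0$. But by \eqref{eq:equiv} and naturality, the two classes have the same restriction to $Y$. Hence $\nu=0$, a contradiction.
\end{proof}

\section{Index theory and the amenable case}\label{sec:tools}

We use four published results. In (T1)--(T3), $G$ is a connected Lie group, $K$ is a maximal compact subgroup, and $n=\dim G/K$. We call $G$ \emph{spin} if the action of $K$ on $\fr g/\fr k$ lifts to the spin group. This can always be arranged by a cover of degree at most two.

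\smallskip\noindent\textbf{(T1) Discrete series are isolated} \cite{Gr}.
If $G$ is unimodular and $\pi$ is an ordinary discrete series, then $C_r^*(G)=I_\pi\oplus\ker\pi$, where $\pi$ maps the ideal $I_\pi$ isomorphically onto the compact operators. (Green shows that $\ker\pi$ is an open point of the reduced primitive ideal space. It is closed because $\pi(C_c(G))$ consists of Hilbert--Schmidt operators.)

Let $p_\pi$ be a minimal projection of $I_\pi$. Its class in $K_0(C_r^*(G))$ is nonzero, and its Plancherel trace is $\tau(p_\pi)=d_\pi$. Its rank in any representation of $C_r^*(G)$ is the multiplicity of $\pi$ there.

\smallskip\noindent\textbf{(T2) The Connes--Kasparov isomorphism} \cite{CEN,Ka}.
If $G$ is spin, then Dirac induction $\DInd:R(K)\to K_n(C_r^*(G))$ is an isomorphism, and $K_{n+1}(C_r^*(G))=0$. If $G$ is also amenable, this is the case $\mathcal C=\C$ of isomorphisms
\[
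K_i^K(\mathcal C)\cong K_{i+n}(\mathcal C\rtimes G),
\]
natural in the separable $G$-$C^*$-algebra $\mathcal C$. For simply connected solvable $G$ the group $K$ is trivial, and this is Connes' Thom isomorphism \cite{Co}.

\smallskip\noindent\textbf{(T3) The $L^2$-index formula} (\cite{CM}; see \cite{Wa} for the $K$-theoretic form).
Let $G$ be unimodular and spin, with $n$ even. Choose any $K$-invariant splitting $\fr g=\fr k\oplus\fr m$, with curvature $\Theta(X,X')=-[X,X']_{\fr k}$ for $X,X'\in\fr m$. Up to a normalization independent of the representation $W$ of $K$, the number $\tau_*(\DInd W)$ is the component of degree $n$ of
\begin{equation}\label{eq:index}
\widehat A(\Theta)\wedge\tr_W\exp(i\Theta/2\pi)\in\textstyle\bigwedge\fr m_\C^* .
\end{equation}
Here $\widehat A(\Theta)$ is the $\widehat A$-form, a power series in $\operatorname{ad}\Theta|_{\fr m}$.

\smallskip\noindent\textbf{(T4) The Dirac index of a discrete series} (\cite{Pa,AS}; \cite{Wo} for infinite centre).
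Let $\widetilde S$ be a simply connected semisimple Lie group and $\widetilde K$ the fixed group of a Cartan involution. Let $\pi_0$ be an irreducible representation that is square-integrable modulo the centre. Then $\widetilde S/\widetilde K$ has even dimension; let $\Sigma^\pm$ be the half-spin representations of $\widetilde K$. For irreducible unitary $W$, the multiplicities $m^\pm(W)$ of $\pi_0$ in $\Ind_{\widetilde K}^{\widetilde S}(\Sigma^\pm\otimes W)$ are finite. The difference $m^+(W)-m^-(W)$ equals $\pm1$ for exactly one $W$, and $0$ for all others.

The difference is the graded multiplicity of $\pi_0$ in the $L^2$ harmonic spinors, so (T4) is the realization of discrete series by Dirac operators. If $\widetilde S$ is compact, then $\Sigma^+=\C$, $\Sigma^-=0$, and the statement is trivial.

\medskip
We apply (T3) twice, with different choices of $\fr m$.

\begin{lemma}\label{lem:ideal}
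If a connected unimodular Lie group has an ordinary discrete series $\pi$, then every nonzero ideal $\fr v$ of $\fr g$ satisfies $\fr v\cap\fr k\ne0$.
\end{lemma}
\begin{proof}
We may assume that $G$ is spin. By (T1) and (T2), $n$ is even. Suppose $\fr v\cap\fr k=0$, and choose $\fr m\supset\fr v$. For $0\neq X\in\fr v$ we have $\Theta(X,\cdot)=0$. So contraction with $X$ annihilates \eqref{eq:index}, and the top-degree component vanishes. By (T2) and (T3), $\tau_*=0$ on $K_0(C_r^*(G))$. This contradicts $\tau(p_\pi)=d_\pi>0$.
\end{proof}

\begin{proposition}\label{prop:amen}
Let $G$ be a connected, amenable, unimodular spin Lie group, possibly compact. If $\pi$ is an ordinary discrete series, then $p_\pi$ is charged.
\end{proposition}
\begin{proof}
Again $n$ is even. Define an index map by (T2) followed by the forgetful map:
\[
\Phi_Y:K_0(\mathcal A(Y))\cong K^0_K(Y)\longrightarrow K^0(Y).
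\]
Write $[p_\pi]=\DInd w$ with $w\in R(K)$. Then $\Phi_\pt[p_\pi]$ is the virtual dimension $\dim w$.

Let $\fr r$ and $\fr n$ be the radical and nilradical of $\fr g$, and put $\fr t=\fr k\cap\fr n$. For $X\in\fr t$, the map $\operatorname{ad}X$ is both semisimple and nilpotent, hence zero. So $T=\overline{\exp\fr t}$ is a central torus.

The algebra $C_r^*(G)$ splits as a direct sum over the characters of $T$. Dirac induction respects this splitting and the corresponding splitting of $R(K)$. Since $p_\pi$ lies in one summand and $\DInd$ is injective, $T$ acts by the same character $\chi$ on all irreducible constituents of $w$.

Amenability implies that Levi subgroups are compact, so $\fr g=\fr k+\fr r$. Choose a $K$-invariant complement $\fr m_1$ of $\fr t$ in $\fr n$. Enlarge it to a $K$-invariant complement $\fr m$ of $\fr k\cap\fr r$ in $\fr r$. Then $\fr g=\fr k\oplus\fr m$, and
\[
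[\fr m,\fr m]\subset[\fr r,\fr r]\subset\fr n=\fr t\oplus\fr m_1 .
\]
Thus $\Theta$ takes values in $\fr t$. For each constituent $W$ of $w$, the form \eqref{eq:index} is therefore $\dim W$ times a form that depends only on $\chi$. It follows that
\[
0<d_\pi=\tau_*(\DInd w)=c(\chi)\dim w
\]
for a constant $c(\chi)$. Hence $\dim w\ne0$.
\end{proof}

Propositions \ref{prop:obs} and \ref{prop:amen} suffice for amenable groups. The next two sections reduce the general case to this one.

\section{Restriction to the radical}

\begin{lemma}\label{lem:mackey}
Let $\pi$ be an ordinary discrete series of a unimodular Lie group $G$. Let $H$ be a closed normal subgroup such that $\pi|_H$ is a multiple of an irreducible representation $\rho$. Then $\rho$ is a discrete series, and
\[
\pi(x)=\tilde\rho(x)\otimes\pi_1(xH).
\]
Here $\tilde\rho$ is a projective extension of $\rho$, and $\pi_1$ is an irreducible projective representation of $G/H$ with square-integrable coefficients.
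\end{lemma}
\begin{proof}
The group $H$ is unimodular. The regular representation of $G$ restricts to a multiple of that of $H$, so $\rho$ is a discrete series. The factorization is Mackey's \cite{Ma}. For a unit vector $u$ and any $x$ we have $\int_H|\langle u,\tilde\rho(x)\rho(h)u\rangle|^2dh=d_\rho^{-1}$. Weil's formula then gives
\[
\int_G|\langle u\otimes v,\pi(x)(u\otimes v')\rangle|^2dx=d_\rho^{-1}\int_{G/H}|\langle v,\pi_1(y)v'\rangle|^2dy.\qedhere
\]
\end{proof}

The next result is close to Anh's structure theory \cite{Anh}. We give a direct proof.

\begin{proposition}\label{prop:rad}
Let $G$ be a connected unimodular Lie group with radical $R$, and let $\pi$ be a projective discrete series. Then $\pi(R)''$ is a type I factor. Equivalently, $\pi|_R$ is a multiple of an irreducible representation.
\end{proposition}
\begin{proof}
We use induction on the dimension. Passing to the normal form does not change $\pi(R)''$. So assume that $\pi$ is ordinary and faithful, that the centre $Z$ is the circle of scalars, and that the claim holds for projective discrete series of groups of dimension less than $\dim G/Z$.

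If $R=Z$ there is nothing to prove. Otherwise the nilradical $N$ is larger than $Z$, since $N=Z$ would make $R$ nilpotent. The maximal compact subgroup of $N$ is a torus normal in $G$. It is therefore central and equals $Z$. Thus $N/Z$ is simply connected.

Let $\fr a/\fr z$ be a minimal nonzero $G$-invariant subspace of the centre of $\fr n/\fr z$. It defines a closed connected normal subgroup $A\subset R$ with $A/Z\cong\R^k$, $k\ge1$. The bracket is a $G$-invariant $\fr z$-valued form on $\fr a/\fr z$. By minimality it is nondegenerate or zero.

\emph{Case 1: the form is nondegenerate.} By the Stone--von Neumann theorem, $\pi|_A$ is a multiple of an irreducible representation $\rho$. The group $G$ acts symplectically on $\fr a/\fr z$, so $G/A$ is unimodular. Lemma \ref{lem:mackey} gives a discrete series $\pi_1$ of $G/A$, and
\[
\pi(R)''=\mathcal B(\HH_\rho)\mathbin{\bar\otimes}\pi_1(R/A)''.
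\]
The induction hypothesis applies to $\pi_1$.

\emph{Case 2: $A$ is abelian.} Let $\chi$ be the central character of $\pi$. Let $\Xi$ be the affine space of characters of $A$ that extend $\chi$. The linear part of the action of $G$ on $\Xi$ is the irreducible representation $(\fr a/\fr z)^*$.

There is no fixed point in $\Xi$. Indeed, the kernel of a fixed character would be a closed normal subgroup isomorphic to $\R^k$, contrary to Lemma \ref{lem:ideal}.

We claim that $R$ is transitive on $\Xi$. Let $\fr h$ be the Lie algebra of affine vector fields on $\Xi$ induced by $\fr g$. By irreducibility, $\fr h$ contains either all constant fields or only the zero one. Suppose the latter. Then $\fr h$ has a faithful irreducible representation, so it is reductive. If $\fr h$ is semisimple or zero, Whitehead's lemma gives a fixed point. Otherwise a nonzero central element has invertible linear part by Schur's lemma, and its unique zero is a fixed point. Both are impossible. So all constant fields lie in $\fr h$. They form an abelian ideal, and hence lie in the image of $\fr r$. This proves the claim.

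Fix $\xi\in\Xi$. The stabilizers $G_\xi$ and $R_\xi$ are connected, because $\Xi$ is simply connected. Since $G_\xi/R_\xi\cong G/R$, the radical of $G_\xi$ is $R_\xi$. As $G_\xi$-modules, $\fr g/\fr g_\xi\cong(\fr a/\fr z)^*$. So the determinants of the adjoint action on $\fr g/\fr g_\xi$ and on $\fr a$ cancel, and $G_\xi/A$ is unimodular.

By the imprimitivity theorem, induction is an equivalence from representations of $G_\xi$ on which $A$ acts by $\xi$ to representations of $G$ on which $Z$ acts by $\chi$. Write $\pi=\Ind_{G_\xi}^G\pi_1$. Being square-integrable, $\pi$ is contained in
\[
\Ind_Z^G\chi\cong\int_\Xi^\oplus\Ind_A^G\xi'\,d\xi' .
\]
By transitivity this is a multiple of $\Ind_A^G\xi$. Hence $\pi_1\subset\Ind_A^{G_\xi}\xi$. In other words, $\pi_1$ is a projective discrete series of $G_\xi/A$.

By induction, $\pi_1(R_\xi)''$ is a type I factor. Finally $\pi|_R=\Ind_{R_\xi}^R(\pi_1|_{R_\xi})$. The imprimitivity theorem for $R$ gives $\pi(R)'\cong\pi_1(R_\xi)'$, which finishes the proof.
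\end{proof}

\section{Every discrete series is charged}\label{sec:nonzero}

\begin{theorem}\label{thm:charged}
Let $\pi$ be an ordinary discrete series of a connected unimodular Lie group $G$. After replacing $G$ by a finite cover, $p_\pi$ is charged.
\end{theorem}
\begin{proof}
\emph{Step 1: an amenable subgroup.}
Let $R$ be the radical and $S=G/R$. By Proposition \ref{prop:rad} and Lemma \ref{lem:mackey},
\[
\pi=\tilde\rho\otimes\pi_0,
\]
where $\tilde\rho$ extends a discrete series $\rho$ of $R$ and $\pi_0$ is a projective discrete series of $S$. By Bargmann's theorem, we may take $\pi_0$ to be an ordinary representation of the universal cover $\widetilde S$. Then $\tilde\rho$ is an ordinary representation of the universal cover $\widetilde G$. The moduli of the coefficients of $\pi_0$ are square-integrable on $S$ and invariant under its centre. Hence that centre is finite.

Let $B\subset G$ be the preimage of a maximal compact subgroup of $S$. It is connected and amenable. It is unimodular, because $G$ is unimodular and $B$ acts on $\fr g/\fr b$ through a compact group. The space $X=G/B=\widetilde S/\widetilde K$ is a symmetric space of noncompact type or a point. It has even dimension by (T4).

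Let $K$ be a maximal compact subgroup of $B$. The inclusions $K\subset B\subset G$ are homotopy equivalences. So after a cover of degree at most four, $B$ is spin and the action of $B$ on $\fr g/\fr b$ lifts to the spin group. We make this replacement and keep the notation. Then $\Sigma^\pm$ are representations of $B$, trivial on $R$.

\emph{Step 2: a natural map.}
Let $\eta\in KK^G(\C,C_0(X))$ be Kasparov's dual Dirac element \cite[\S5]{Ka}. Its module is the space of $C_0$-sections of $G\times_B(\Sigma^+\oplus\Sigma^-)$. Its operator is Clifford multiplication by the gradient of $(1+\operatorname{dist}(o,\cdot)^2)^{1/2}$, where $o$ is a base point.

Take the Kasparov product with the reduced descent of $1_{C(Y)}\otimes\eta$. Then apply the imprimitivity Morita equivalence between $C_0(Y\times X)\rtimes_rG$ and $C(Y)\rtimes B$. This gives homomorphisms
\[
\Psi_Y:K_0(C(Y)\rtimes_rG)\longrightarrow K_0(C(Y)\rtimes B),
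\]
natural in $Y$. We shall show that
\begin{equation}\label{eq:psi}
\Psi_\pt[p_\pi]=\pm[p_\varrho]\quad\text{for a discrete series $\varrho$ of $B$.}
\end{equation}
Composing $\Psi$ with the index map for $B$ from Proposition \ref{prop:amen} then proves the theorem.

By construction, $\Psi_\pt$ is given by a Kasparov $(C_r^*(G),C^*(B))$-module $\mathcal E^+\oplus\mathcal E^-$. For each unitary representation $\varrho$ of $B$,
\begin{equation}\label{eq:local}
\mathcal E^\pm\otimes_\varrho\HH_\varrho\cong\Ind_B^G(\Sigma^\pm\otimes\varrho)
\end{equation}
as representations of $G$. The class $\Psi_\pt[p_\pi]$ is the index of a $C^*(B)$-Fredholm operator $p_\pi\mathcal E^+\to p_\pi\mathcal E^-$.

\emph{Step 3: the support of the index.}
By (T1) for $R$, the summand $I_\rho$ defines a central projection $z$ in the multiplier algebra of $C^*(R)$. The class of $\rho$ is $G$-invariant, so $z$ is $G$-invariant. In particular it gives a central multiplier of $C^*(B)$.

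Let $\varrho$ be irreducible with $\varrho(z)=0$. The group $R$ acts on the fibres of \eqref{eq:local} by multiples of conjugates of $\varrho|_R$, so $z$ acts there as $0$. Since $\pi(z)=1$, the representation $\pi$ does not occur in \eqref{eq:local}. This holds for all such $\varrho$, so $p_\pi\mathcal E^\pm(1-z)=0$. Therefore $\Psi_\pt[p_\pi]\in K_0(zC^*(B))$.

Let $\varrho$ be irreducible with $\varrho(z)=1$. Then $\varrho|_R$ is a multiple of $\rho$. As $B/R$ is compact, Weil's formula shows that $\varrho$ is a discrete series. By (T1) for $B$, the algebra $zC^*(B)$ is the direct sum of the ideals $I_\varrho$ of these representations. Hence
\[
\Psi_\pt[p_\pi]=\sum_\varrho n_\varrho[p_\varrho],
\]
where $n_\varrho$ is the index of a Fredholm operator between the ranges of $p_\pi$ in the two spaces \eqref{eq:local}.

\emph{Step 4: the coefficients.}
On the preimage of $B$ in $\widetilde G$, each of these $\varrho$ has the form $\tilde\rho\otimes W$ for a unique irreducible representation $W$ of $\widetilde K$. Then
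\[
\Ind_B^G(\Sigma^\pm\otimes\varrho)\cong\tilde\rho\otimes\Ind_{\widetilde K}^{\widetilde S}(\Sigma^\pm\otimes W).
\]
Since $\tilde\rho$ is irreducible on the radical, $\pi=\tilde\rho\otimes\pi_0$ occurs here with the finite multiplicity $m^\pm(W)$. The index of an operator between finite-dimensional spaces is the difference of their dimensions. So $n_\varrho=m^+(W)-m^-(W)$.

By (T4) this vanishes unless $W$ is the exceptional representation $W_0$, for which it is $\pm1$. It remains to check that $\tilde\rho\otimes W_0$ descends to $B$. The central subgroup $\ker(\widetilde G\to G)$ acts on $\tilde\rho\otimes W_0$ by a character, and it acts by the same character on both induced representations. One of them contains $\pi$, so the character is trivial. This proves \eqref{eq:psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose the family is a Riesz basis. Then each $\Rel(\Lambda_i)$ is finite. By \eqref{eq:samp}, the analysis operator depends norm-continuously on the $g_i$ for $\|\cdot\|_*$. Invertibility is an open condition, so we may assume $g_i\in\mathcal D_\pi$.

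Pass to the normal form, and then to the finite cover given by Theorem \ref{thm:charged} for the conjugate representation $\bar\pi$. Lift or project the index sets at each step. Now $G$ is a connected noncompact Lie group and $\pi$ is ordinary. By \eqref{eq:gard} and a second perturbation, we may assume that each $g_i$ is a finite sum of vectors $\pi(F)v$ with $F\in C_c(G)$.

Choose $e$ with $\|e\|^2=d_\pi$, so that $V_e$ is an isometry. The map $f\otimes\bar v\mapsto d_\pi^{1/2}V_vf$ identifies $\HH\otimes\overline\HH$ with the $\bar\pi$-isotypic subspace of the right regular representation. By (T1), $I_{\bar\pi}$ acts as $1\otimes\mathcal K(\overline\HH)$ on this subspace and as zero on its complement. Hence $V_vV_e^*\in I_{\bar\pi}$ for every $v$, and $V_eV_e^*$ is a minimal projection of $I_{\bar\pi}$. This projection is charged, so Proposition \ref{prop:obs} gives a contradiction.
\end{proof}

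\section{Density and overcompleteness}

We return to the setting of the introduction. Let $g\in\mathcal B^2_\pi$, normalized so that $\|g\|=1$, and write $g_x=\pi(x)g$. In this section index families may have repetitions.

Let $\mathcal F$ be the set of $\Lambda$ for which $\pi(\Lambda)g$ is a frame with bounds $c_1,c_2$. Let $\mathcal R$ be the corresponding set for Riesz sequences. Both are invariant under left translation, and $\Rel$ is bounded on both.

For $\Lambda\in\mathcal F\cup\mathcal R$, the operator $S_\Lambda=\sum_\lambda\langle\cdot,g_\lambda\rangle g_\lambda$ has spectrum in $\{0\}\cup[c_1,c_2]$. Let $P_\Lambda$ be its range projection and $S_\Lambda^\dagger$ its pseudoinverse. Put $a_\Lambda(x)=\langle S_\Lambda^\dagger g_x,g_x\rangle$. The numbers $a_\Lambda(\lambda)$, $\lambda\in\Lambda$, are the diagonal entries of the projection of $\ell^2(\Lambda)$ onto the range of the analysis operator. So they lie in $[0,1]$, and they all equal $1$ exactly when $\pi(\Lambda)g$ is a Riesz sequence.

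The first lemma makes Theorem \ref{A} uniform, by Beurling's method of weak limits.

\begin{lemma}\label{lem:unif}
Under the hypotheses of Theorem \ref{B}, there are $\varepsilon\in(0,1)$ and a compact symmetric unit neighbourhood $C$ such that for all $x\in G$:
\begin{enumerate}
\item if $\Lambda\in\mathcal F$, then $a_\Lambda(\lambda)\le1-\varepsilon$ for some $\lambda\in\Lambda\cap xC$;
\item if $\Lambda\in\mathcal R$, then $\int_{xC}(1-\|P_\Lambda g_y\|^2)\,dy\ge\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
The families with a given bound on $\Rel$ form a compact metrizable space in the vague topology. On this space $\Lambda\mapsto S_\Lambda$ is bounded and strongly continuous. Indeed, $x\mapsto\langle\cdot,g_x\rangle g_x$ is norm continuous. Moreover \eqref{eq:samp} and $\|g\|_*<\infty$ give a uniform Bessel bound and, for each $f$, uniformly small tails in the sum $S_\Lambda f$.

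It follows that $\mathcal F$ is compact. So is $\mathcal R$, since Riesz bounds are tested on finite subfamilies. By the continuous functional calculus, $P_\Lambda$ and $S_\Lambda^\dagger$ are strongly continuous on both sets.

Let $C_k$ be increasing compact symmetric unit neighbourhoods whose interiors cover $G$. Suppose (1) fails for every choice of $\varepsilon$ and $C$. After translating, we find $\Lambda_k\in\mathcal F$ with $a_{\Lambda_k}>1-1/k$ on $\Lambda_k\cap C_k$. A subsequence converges to some $\Gamma\in\mathcal F$. Each $\gamma\in\Gamma$ is a limit of points of the $\Lambda_k$, so $a_\Gamma(\gamma)=1$. Thus $\pi(\Gamma)g$ is a Riesz basis, contrary to Theorem \ref{A}.

If (2) fails, the same argument and Fatou's lemma give $\Gamma\in\mathcal R$ with $\|P_\Gamma g_y\|=1$ for almost every $y$. Then $P_\Gamma=1$, and again $\pi(\Gamma)g$ is a Riesz basis.
\end{proof}

For frames, the next lemma is essentially the identity in \cite[Theorem 3.2]{CV}.

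\begin{lemma}\label{lem:mass}
Let $G$ be amenable and $\Lambda\in\mathcal F\cup\mathcal R$. Uniformly in $x$, with $E=xE_n$,
\[
\sum_{\lambda\in\Lambda\cap E}a_\Lambda(\lambda)=d_\pi\int_E\|P_\Lambda g_y\|^2dy+o(\mu(E))\qquad(n\to\infty).
\]
\end{lemma}
\begin{proof}
Put $\kappa(y,\lambda)=\langle g_y,S_\Lambda^\dagger g_\lambda\rangle\langle g_\lambda,g_y\rangle$. The frame expansion and the orthogonality relations give
\begin{equation}\label{eq:marg}
\sum_\lambda\kappa(y,\lambda)=\|P_\Lambda g_y\|^2,\qquad\int_G\kappa(y,\lambda)\,dy=d_\pi^{-1}a_\Lambda(\lambda).
\end{equation}
So it suffices to bound the mass of $|\kappa|$ on the pairs $(y,\lambda)$ with exactly one member in $E$.

By Cauchy--Schwarz, $c=\sup_y\sum_\lambda|\kappa(y,\lambda)|$ is finite. Let $\varepsilon>0$. Cauchy--Schwarz and \eqref{eq:samp} give a compact symmetric unit neighbourhood $C$ with
\[
\sup_y\sum_{\lambda\notin yC}|\kappa(y,\lambda)|\le\varepsilon,\qquad\sup_\lambda\int_{(\lambda C)^c}|\kappa(y,\lambda)|\,dy\le\varepsilon.
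\]
The pairs with $\lambda\notin yC$ contribute at most $\varepsilon(\mu(E)+\#(\Lambda\cap E))=\varepsilon\,O(\mu(E))$. The other pairs have $y\in EC\cap E^cC$. They contribute at most $c\,\mu(EC\cap E^cC)=o(\mu(E))$.
\end{proof}

We need one more counting fact. Let $\nu$ be a positive Radon measure and $C$ a compact symmetric unit neighbourhood. Fubini's theorem gives $\mu(C)\nu(E)=\int_G\nu(E\cap yC)\,dy$. Hence
\begin{equation}\label{eq:count}
\mu(E\setminus E^cC)\inf_y\nu(yC)\le\mu(C)\nu(E)\le\mu(EC)\sup_y\nu(yC).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}(2) and (3)]
Take $\varepsilon$ and $C$ from Lemma \ref{lem:unif}, and let $E=xE_n$.

For $\Lambda\in\mathcal F$ put $\nu=\sum_\lambda(1-a_\Lambda(\lambda))\delta_\lambda$. Lemma \ref{lem:mass} gives
\[
\#(\Lambda\cap E)=d_\pi\mu(E)+\nu(E)+o(\mu(E)).
\]
By \eqref{eq:count}, $D^-(\Lambda)\ge d_\pi+\varepsilon/\mu(C)$.

For $\Lambda\in\mathcal R$ put $d\nu=(1-\|P_\Lambda g_y\|^2)\,dy$. Now
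\[
\#(\Lambda\cap E)=d_\pi\mu(E)-d_\pi\nu(E)+o(\mu(E)),
\]
so $D^+(\Lambda)\le d_\pi-d_\pi\varepsilon/\mu(C)$. This proves (2).

If $\Lambda$ is a lattice, then $a_\Lambda$ has a constant value $a$ on $\Lambda$, and $\kappa(\gamma y,\gamma\lambda)=\kappa(y,\lambda)$ for $\gamma\in\Lambda$. Unfolding \eqref{eq:marg} gives
\[
d_\pi\int_{\Lambda\backslash G}\|P_\Lambda g_y\|^2dy=a.
\]
For a frame, $P_\Lambda=1$, and $a<1$ by Theorem \ref{A}. For a Riesz sequence, $a=1$, and $P_\Lambda\ne1$ by Theorem \ref{A}. This proves (3).
\end{proof}

For the removal statements we use Bownik's selector form \cite{Bo} of the Marcus--Spielman--Srivastava theorem \cite{MSS}, as stated in \cite[Section 2]{BV}:

\begin{quote}
Let $(u_i)$ have Bessel bound $1$, with $\|u_i\|^2\le\alpha$. Let $(J_k)$ be disjoint sets of at least $r$ indices each. Then one can choose one index from each $J_k$ so that the chosen vectors have Bessel bound $(r^{-1/2}+\alpha^{1/2})^2$.
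\end{quote}

\begin{proof}[Proof of Theorem \ref{B}(1) and Theorem \ref{Cthm}]
Let $\pi(\Lambda)g$ be a frame and $0<\alpha<1$. Put $\Lambda_\alpha=\{\lambda\in\Lambda:a_\Lambda(\lambda)\le\alpha\}$. Choose an integer $r$ with $r^{-1/2}+\alpha^{1/2}<1$, and a compact symmetric unit neighbourhood $C$.

Take a maximal disjoint family $(J_k)$ of $r$-element subsets of $\Lambda_\alpha$, each contained in a left translate of $C$. The remainder $\Lambda_\alpha\setminus\bigcup_kJ_k$ has fewer than $r$ points in each $xC$.

The vectors $u_\lambda=S_\Lambda^{-1/2}g_\lambda$ form a Parseval frame with $\|u_\lambda\|^2=a_\Lambda(\lambda)$. The selector theorem gives a set $\Gamma$, consisting of one point from each $J_k$, such that $(u_\gamma)_{\gamma\in\Gamma}$ has Bessel bound less than $1$. Hence $\pi(\Lambda\setminus\Gamma)g$ is a frame.

For Theorem \ref{B}(1), use Lemma \ref{lem:unif} to choose $\alpha$ with $\Lambda_\alpha$ relatively dense. As $G$ is noncompact, we can choose $C$ so that each $xC$ contains at least $r$ points of $\Lambda_\alpha$. Then each $xC$ meets some $J_k$. So each $xC^3$ meets $\Gamma$, and $\Gamma$ is relatively dense.

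For Theorem \ref{Cthm}, choose $\alpha$, then $r$, then $C$, so that
\[
\beta:=d_\pi/\alpha+r/\mu(C)<d_\pi+\varepsilon.
\]
We count points in $E=xE_n$, up to errors $o(\mu(E))$ that are uniform in $x$.
\begin{itemize}
\item By Lemma \ref{lem:mass}, $\Lambda\setminus\Lambda_\alpha$ has at most $d_\pi\mu(E)/\alpha$ points in $E$.
\item By \eqref{eq:count}, the remainder has at most $r\mu(E)/\mu(C)$ points in $E$.
\item The union of the $J_k$ has at most $r\,\#(\Gamma\cap EC^2)$ points in $E$. By \eqref{eq:samp} and the F\o lner property, we may replace $EC^2$ by $E$.
\end{itemize}
Thus $\#(\Lambda\cap E)\le\beta\mu(E)+r\,\#(\Gamma\cap E)+o(\mu(E))$, which gives
\[
D^+(\Lambda\setminus\Gamma)-\beta\le(1-1/r)\,(D^+(\Lambda)-\beta).
\]
The parameters $\alpha,r,C$ do not depend on the frame bounds, so we can repeat this step. Since $D^+(\Lambda)<\infty$, finitely many steps give a frame of upper density at most $d_\pi+\varepsilon$.
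\end{proof}

\section{Wavelets and shearlets}

\begin{proof}[Proof of Theorem \ref{D}]
Let $G=\R^d\rtimes H$, with $H$ as in \eqref{eq:shear}. It is simply connected and solvable, of dimension $2d$. By (T2), the Thom isomorphisms $K_0(\mathcal A(Y))\cong K^0(Y)$ form an index map. So every projection with nonzero class in $K_0(C^*(G))\cong\Z$ is charged.

The dual action $h^T\xi=(a\xi_1,\sqrt a(s\xi_1+\xi'))$ is simply transitive on each of $O_\pm$, and $\HH_\pm$ are irreducible. Choose $e_\pm$ with $\widehat e_\pm\in C_c^\infty(O_\pm)$ and $\int_H|\widehat e_\pm(h^T\xi)|^2dh=1$ on $O_\pm$. By Plancherel's theorem, $V_{e_\pm}$ is an isometry on $\HH_\pm$. Put $p_\pm=V_{e_\pm}V_{e_\pm}^*$.

Take $e=e_+$ if $\HH=\HH_+$, and $e=e_++e_-$ if $\HH=L^2(\R^d)$. Then $V_e$ is an isometry on $\HH$, and $p=V_eV_e^*$ equals $p_+$ or $p_++p_-$ respectively.

\emph{Decay.} Let $\psi$ satisfy \eqref{eq:decay}. Put
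\[
w(b,h)=1+|b|+|s|+a+a^{-1},\qquad u(\xi)=1+|\xi|+|\xi_1|^{-1}.
\]
We have
\[
V_e\psi(b,h)=|\det h|^{1/2}\int\widehat\psi(\xi)\,\overline{\widehat e(h^T\xi)}\exp(2\pi i\,b\cdot\xi)\,d\xi.
\]
On the support of the integrand, $a\asymp|\xi_1|^{-1}$ and $|s|\lesssim(a^{-1/2}+|\xi'|)/|\xi_1|$. Hence $w(0,h)\lesssim u(\xi)^2$ there. The factor $\det h$ and the $\xi$-derivatives of $\widehat e(h^T\xi)$ are bounded by powers of $w(0,h)$. Integration by parts therefore gives $|V_e\psi|\lesssim w^{-\ell}$ for any prescribed $\ell$, provided $N$ is large in terms of $\ell$ and $d$.

Left multiplication by elements of $Q$ changes $w$ by a bounded factor. The Haar density and $\Delta^{-1/2}$ are bounded by powers of $w$. So $\|V_e\psi\|_\sharp<\infty$ for a suitable $N=N(d)$.

The same estimate applies to $V_{e_\pm}e_\pm$. The projection $p_\pm$ is the image of the integrable function $\Delta^{-1/2}\overline{V_{e_\pm}e_\pm}$ in the right regular representation, so $p_\pm\in C^*(G)$. Since $\psi_i=V_e^*(V_e\psi_i)$, the $\psi_i$ have the form required in Proposition \ref{prop:obs}, with $v=e$. It remains to show that $[p]\ne0$.

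\emph{The class of $p$.} The Fourier transform in $b$ identifies $C^*(G)$ with $C_0(\R^d)\rtimes H$. By simple transitivity, the two ideals $C_0(O_\pm)\rtimes H$ are isomorphic to the compact operators. The supports of $\widehat e_\pm$ show that $p_+$ lies in one of these ideals and $p_-$ in the other. They are minimal projections, because their ranges are irreducible under left translation.

The quotient by either ideal is the crossed product of a closed half-space by $H$. A closed half-space has zero $K$-theory. By the Thom isomorphism for $H$, so does the quotient. The six-term exact sequence now shows that each of $[p_+]$ and $[p_-]$ generates $K_0(C^*(G))\cong\Z$.

The map $\xi\mapsto-\xi$ commutes with $H$ and exchanges the two ideals. It acts on $K^d(\R^d)$ by $(-1)^d$. By naturality of the Thom isomorphism,
\[
[p_-]=(-1)^d[p_+].
\]
Thus $[p]=[p_+]\ne0$ if $\HH=\HH_+$, and $[p]=2[p_+]\ne0$ if $d$ is even and $\HH=L^2(\R^d)$. Proposition \ref{prop:obs} completes the proof.
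\end{proof}

For odd $d$ the two classes cancel. This agrees with the existence of Meyer's wavelet basis for $L^2(\R)$.

\end{document}
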